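\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\Wick#1{\mathord{{:}{#1}{:}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks

\title[Cutoff for the dynamical $\Phi^4_2$ model]{Cutoff for the dynamical $\Phi^4_2$ model in the whole high temperature phase}
\author{Claude}
\date{Autonomous unpublished manuscript}
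\keywords{Stochastic quantization, singular SPDE, mixing time, cutoff phenomenon, spectral gap}
\subjclass[2020]{60H17, 81S20, 60J25, 82C20}

\begin{document}

\begin{abstract}
We study the mixing time of the stochastic quantization equation of the $\Phi^4$ model on the two-dimensional torus of side length $L$, in total variation and from the worst initial condition. Whenever the susceptibility is finite, we prove that the spectral gap converges to a limit $g>0$ as $L\to\infty$ and that the dynamics has cutoff at time $g^{-1}\log L$, with a window $O(\log\log L)$. When the susceptibility is infinite, the mixing time is not $O(\log L)$. The proof uses weighted bounds on the linearized equation to move the initial condition into a small and local shift of the noise. A comparison with an erasure channel then takes the place of the exact coalescence used by Lubetzky and Sly for the Ising model.
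\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Fix $\lambda>0$ and $a\in\R$. On the torus $\T_L=(\R/L\Z)^2$, Euclidean $\Phi^4_2$ theory is described by the probability measure
\begin{equation}
 \mu_L(d\phi)\propto\exp\left(-\int_{\T_L}\Big(\frac\lambda4\Wick{\phi^4}+\frac a2\Wick{\phi^2}\Big)dx\right)\mu_{0,L}(d\phi),
\end{equation}
where $\mu_{0,L}$ is the centered Gaussian measure with covariance $(1-\Delta)^{-1}$. Wick powers are taken with the counterterm of the plane, which does not depend on $L$. Side lengths are always even integers, at least $8$. The measure $\mu_L$ is reversible for the stochastic quantization equation
\begin{equation}\label{eq:sq}
 \partial_t\Phi=(\Delta-1)\Phi-\lambda\Wick{\Phi^3}-a\Phi+\sqrt2\,\xi,
\end{equation}
in which $\xi$ is space-time white noise. For small $\alpha>0$, this equation defines a Markov semigroup $(P^L_t)_{t\ge0}$ on the H\"older--Besov space $\cC^{-\alpha}(\T_L)$; see \cite{DPD03,MW17,TW18}. Our subject is the time it needs to reach equilibrium when $L$ is large. Set
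\begin{equation}
 d_L(t)\coloneqq\sup_{\phi\in\cC^{-\alpha}(\T_L)}\|P^L_t(\phi,\cdot)-\mu_L\|_{\TV},\qquad
 \tmix^L(\eta)\coloneqq\inf\{t\ge0\,;\,d_L(t)\le\eta\}.
\end{equation}
The dynamics has \emph{cutoff} if $\tmix^L(\eta)/\tmix^L(1-\eta)\to1$ as $L\to\infty$ for every $\eta\in(0,1)$; see \cite{Dia96}. We write $g_L$ for the spectral gap of $(P^L_t)$ in $L^2(\mu_L)$, and
\begin{equation}
 \chi_L\coloneqq L^{-2}\int\langle\phi,1\rangle^2\,\mu_L(d\phi),\qquad \chi\coloneqq\sup_L\chi_L
\end{equation}
for the susceptibility. There is a critical value $a_c(\lambda)\in\R$ such that $\chi<\infty$ for $a>a_c(\lambda)$ and $\chi=\infty$ for $a<a_c(\lambda)$; see \cite{BDW25}. By the high temperature phase we mean the region $\chi<\infty$.

Let us recall what is known about the relaxation of \eqref{eq:sq}. On a fixed torus, $d_L(t)$ decays exponentially \cite{TW18}. Bauerschmidt and Dagallier \cite{BD24} proved a logarithmic Sobolev inequality, uniform in $L$, throughout the high temperature phase. Bauerschmidt, Dagallier and Weber \cite{BDW25} combined it with bounds on the propagation speed and on the entropy at time one, and deduced that the dynamics on the plane is ergodic for $a>a_c(\lambda)$. For the three-dimensional model at small coupling, ergodicity in infinite volume was proved in \cite{DHYZ25}. Entropy arguments of the type in \cite{BDW25} lead to upper bounds of order $\log L$ for the mixing time. Their prefactor is governed by the logarithmic Sobolev constant, and they do not decide whether cutoff occurs.

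For the Ising model, cutoff on large tori was proved by Lubetzky and Sly \cite{LS13} under strong spatial mixing, with a window $O(\log\log L)$. They later obtained a bounded window throughout the high temperature phase \cite{LS16}; see \cite{YS26} for recent work on the Potts model. These methods use that an update can erase the dependence of a spin on the past, and \eqref{eq:sq} has no such updates. For diffusions, Salez \cite{Sal25} proved a general cutoff criterion under nonnegative curvature. It does not apply here, because the formal Hessian of the action contains the renormalized potential $3\lambda\Wick{\phi^2}$, which has no lower bound. Cutoff for SPDEs has been studied in the small noise limit, for instance in \cite{BHP23}. To our knowledge, cutoff in the large volume limit has remained open for \eqref{eq:sq} at every value of $\lambda>0$ and $a$.

A related work is the recent proof by Nagoji \cite{Nag26} of $L^p$-uniqueness for the generator of \eqref{eq:sq} on the plane. It rests on weighted estimates for the linearized equation
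\begin{equation}\label{eq:intro-J}
 \partial_tJ=(\Delta-1-a)J-3\lambda\Wick{\Phi^2}J .
\end{equation}
As in \cite{KT25,DHYZ25}, these are obtained by restarting \eqref{eq:intro-J} on short intervals on which, by coming down from infinity, the coefficient is controlled by the noise alone. We prove similar estimates on an event of high probability, using deterministic intervals and the a priori bound of \cite[Lemma~A.1]{Nag26}. The resulting bounds show that a change of the initial condition can be traded for a shift of the noise, and that the shift depends on the change in a local way. After a time of order $\log\log L$, the shift is small at most places. We prove that observing such a shifted noise is less informative than observing the state on a sparse random set. This reduces the problem to tori of side length $(\log L)^{O(1)}$, where the spectral gap gives the sharp rate.

Our main result is the following.

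\begin{thm}\label{thm:main}
Let $\lambda>0$ and $a\in\R$ be such that $\chi<\infty$. Then $g\coloneqq\lim_{L\to\infty}g_L$ exists in $(0,\infty)$, and there is $C>0$ such that
\begin{equation}
 \lim_{L\to\infty}d_L\big(g^{-1}\log L-C\log\log L\big)=1,\qquad
 \lim_{L\to\infty}d_L\big(g^{-1}\log L+C\log\log L\big)=0 .
\end{equation}
In particular, $\tmix^L(\eta)=g^{-1}\log L+O(\log\log L)$ for every $\eta\in(0,1)$, and the dynamics has cutoff.
\end{thm}

The assumption cannot be weakened.

\begin{thm}\label{thm:slow}
If $\chi=\infty$, then $\limsup_{L\to\infty}\tmix^L(1/4)/\log L=\infty$.
\end{thm}

\begin{cor}[Fast mixing and cutoff]
For every $\lambda>0$ and $a\in\R$, one has $\tmix^L(1/4)=O(\log L)$ if and only if $\chi<\infty$, and in that case there is cutoff.
\end{cor}

\begin{rem}
The overall plan comes from \cite{LS13}: make the dependence on the past sparse, apply hypercontractivity on small tori, and compare the gaps of different tori. What we add is a way to obtain sparseness without coalescence. Turning a change of the initial condition into a shift of the noise is a standard route to Harnack inequalities \cite{ATW06} and to the strong Feller property \cite{HM18}. Lemma~\ref{lem:erasure} is a continuous-time Hellinger version of the comparisons with erasure channels due to Polyanskiy and Wu \cite{PW17,PW19}. We do not claim that the window $\log\log L$ is optimal.
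\end{rem}

Section~\ref{sec:pre} fixes notation and states the results quoted from the literature. In Section~\ref{sec:proof} we derive both theorems from two lemmas. The first is proved in Section~\ref{sec:linear}, along with the estimates on the linearized equation, and the second in Section~\ref{sec:sparse}. The appendix contains the a priori bounds.

\section{Preliminaries}\label{sec:pre}

Constants $C,c>0$, and those implicit in $\lesssim$, depend only on $\lambda$ and $a$ and may change from line to line.

\subsection{Weighted function spaces}
Distributions on a torus are identified with periodic distributions on $\R^2$. We write $\|\cdot\|_\beta$ for the norm of $\cC^\beta(\R^2)$. For $0<\beta<1$ we take it to be the supremum norm plus the H\"older seminorm over distances at most one. Let $\psi_z=\psi_0(\cdot-z)$, $z\in\Z^2$, be a smooth nonnegative partition of unity with $\operatorname{supp}\psi_0\subset[-1,1]^2$. For $x\in\R^2$, put
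\begin{equation}
 \|f\|_{\beta,x}\coloneqq\sup_{z\in\Z^2}e^{-|z-x|}\|\psi_zf\|_\beta .
\end{equation}
Then $\|f\|_\beta\simeq\sup_x\|f\|_{\beta,x}$, and $|f(x)|\lesssim\|f\|_{1/2,x}$. If $f$ vanishes on the ball $B(x,r)$, then $\|f\|_{\beta,x}\lesssim e^{-r}\|f\|_\beta$.

Let $0<\alpha<1/4$, let $\beta'\le\beta$ belong to $\{-\alpha,1/2,3/4\}$, and let $0<r\le1$. The Schauder and product estimates \cite[Chapter~2]{BCD11}, together with the Gaussian decay of the heat kernel, give
\begin{equation}\label{eq:schauder}
 \|e^{r\Delta}f\|_{\beta,x}\lesssim r^{-(\beta-\beta')/2}\|f\|_{\beta',x},\qquad
 \|Uf\|_{-\alpha,x}\lesssim\|U\|_{-\alpha}\|f\|_{1/2,x}.
\end{equation}
Mollifying at scale $h\in(0,1]$, we also have, uniformly in $L$,
\begin{equation}\label{eq:interp}
 \|f\|_{1/2}\lesssim h^{-5/2}\|f\|_{L^1(\T_L)}+h^{1/4}\|f\|_{3/4}.
\end{equation}

\subsection{The semigroup}
The Dirichlet form of $(P_t^L)$ is the closure of $\mathcal E(F)=\int\|DF\|^2_{L^2(\T_L)}d\mu_L$ on smooth cylindrical functions \cite{RZZ17,DD20}. Testing with linear functions gives
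\begin{equation}\label{eq:poincare}
 g_L\Var_{\mu_L}\langle\phi,f\rangle\le\|f\|^2_{L^2(\T_L)},\qquad\text{and in particular}\quad g_L\le1/\chi_L .
\end{equation}
We show in Lemma~\ref{lem:gap-upper} that $g_L\le C$ for all $L$. The next result is \cite[Theorem~1.1]{BD24}, in the continuum form used in \cite{BDW25}. Its second sentence follows from the first by \cite{Gro75}.

\begin{lem}\label{lem:lsi}
If $\chi<\infty$, there is $\gamma>0$ such that $\operatorname{Ent}_{\mu_L}(F^2)\le\frac2\gamma\mathcal E(F)$ for all $L$ and all $F$ in the form domain. Consequently $g_L\ge\gamma$, and $\|P^L_tf\|_{L^2(\mu_L)}\le\|f\|_{L^p(\mu_L)}$ whenever $(p-1)e^{2\gamma t}\ge1$.
\end{lem}

The Hellinger distance $H$ between probability measures is given by $H^2(\pi,\pi')=1-\int\sqrt{d\pi\,d\pi'}$. It is a metric and does not increase under Markov kernels. Its square is convex and is subadditive on product measures. Moreover,
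\begin{equation}\label{eq:hell}
 H^2(\pi,\pi')\le\|\pi-\pi'\|_{\TV}\le\sqrt2\,H(\pi,\pi').
\end{equation}
We put $H_L(t)\coloneqq\sup_\phi H(P^L_t(\phi,\cdot),\mu_L)$.

\subsection{A local decomposition of the solution}
Let $\xi$ be white noise on $\R\times\T_L$, with filtration $(\cF_t)$. As in \cite{Hai14}, we multiply the heat kernel of $\partial_t-\Delta$ by a smooth cutoff that equals one near the origin and is supported in $\{|t|<1,|x|<1\}$. Call the result $G$. Then $(\partial_t-\Delta)G=\delta_0+G'$, where $G'$ is smooth, and both kernels are supported in $\{0\le t<1,|x|<1\}$. Set $Z=\sqrt2\,G*\xi$ and $Z'=\sqrt2\,G'*\xi$. Writing $\Phi=Z+v$ turns \eqref{eq:sq} into
\begin{equation}\label{eq:v}
 \partial_tv=\Delta v-\lambda v^3-X_1v^2-X_2v-X_3,
\end{equation}
where
\[
 X_1=3\lambda Z,\qquad X_2=3\lambda\Wick{Z^2}+1+a,\qquad X_3=\lambda\Wick{Z^3}+(1+a)Z+Z'.
\]
The Wick powers use the counterterm of \eqref{eq:sq}. At times $t>s$, the field $Z$ differs by a smooth function from the solution of the linear equation started at time $s$. By the binomial formula for Wick powers, $Z+v$ is therefore the usual solution of \cite{DPD03,MW17}. In particular, for $t\ge s$, $\Phi_t$ is a function of $\Phi_s$ and of the noise in $[s,t]$.

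The advantage of this decomposition is locality. The $X_j$ are stationary and continuous in time with values in $\cC^{-\alpha}$. Near $(t,x)$ they are determined by the noise in $[t-1,t]\times B(x,1)$, through a rule that does not depend on $L$. We fix $\alpha\in(0,1/8)$ so small that Lemma~\ref{lem:cdfi} holds.

From now on, $n$ is a large integer and all tori have side length at most $e^n$. We call a quantity \emph{negligible} if it is $O(e^{-cn^3})$. Square roots of negligible quantities are negligible, and so are their products with $e^{Cn^2}$. For $0\le t\le n^2+1$, let
\begin{equation}
 \Omega_t\coloneqq\Big\{\max_j\sup_{0\le r\le t}\|X_j(r)\|_{-\alpha}\le n^5\Big\}\in\cF_t,\qquad \Omega\coloneqq\Omega_{n^2+1}.
\end{equation}
By \eqref{eq:tail} and a union bound, $\P(\Omega^c)$ is negligible. By Lemma~\ref{lem:cdfi}, we can fix an integer $k_0\ge5$ such that $K\coloneqq n^{k_0}$ has the following property. On $\Omega_t$, every solution of \eqref{eq:v} started at a time $s\ge0$ satisfies
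\begin{equation}\label{eq:K}
 \|v_r\|_{3/4}\le\frac K{\min\{r-s,1\}},\qquad s<r\le t,
\end{equation}
whatever its initial condition. We set
\begin{equation}
 R\coloneqq K^{50},\qquad\tau\coloneqq R^{-1},
\end{equation}
and call a side length $\ell$ \emph{small} if $8R\le\ell\le R^2$.

Finally, let $v^\pm$ be the solutions of \eqref{eq:v} on $\T_L$ started at time $1$ from the constants $\pm K$. Put $\Phi^\pm=Z+v^\pm$ and
\[
 m_L(t)\coloneqq\E[v^+_t(0)],\qquad\bar m_L(t)\coloneqq\sup_{t-1\le r\le t}m_L(r).
\]
Translation invariance and the symmetry $(\xi,v)\mapsto(-\xi,-v)$ give
\begin{equation}\label{eq:mean}
 \E\langle\Phi^+_t,1\rangle=L^2m_L(t),\qquad\E\int_{\T_L}(v^+_t-v^-_t)\,dx=2L^2m_L(t).
\end{equation}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:slow}}\label{sec:proof}

The theorems follow from two lemmas. The first identifies the decay rate on small tori and is proved in Section~\ref{sec:linear}.

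\begin{lem}\label{lem:small}
Let $\ell$ be small and $2\le t\le n^2$.
\begin{enumerate}
\item For $8R\le L\le e^n$, the difference $m_L(t)-m_\ell(t)$ is negligible, and on $\T_L$ we have $\Var\langle\Phi^+_t,1\rangle\lesssim L^2R^2$.
\item If $t\ge3$, then $\bar m_\ell(t)\ge n^{-C}e^{-g_\ell t}$.
\item If $\chi<\infty$, then $H_\ell(t)+m_\ell(t)\le n^Ce^{-g_\ell t}$.
\end{enumerate}
\end{lem}

The second, proved in Section~\ref{sec:sparse}, reduces mixing on $\T_L$ to mixing on a small torus.

\begin{lem}\label{lem:reduction}
Assume $\chi<\infty$, and let $n=\lceil\log L\rceil$ and $\ell=30nR$. As $L\to\infty$, uniformly in $1\le t\le n^2/2$,
\begin{equation}\label{eq:reduction}
 d_L(t+C\log n)\le CL\,H_\ell(t)+o(1).
\end{equation}
\end{lem}

\begin{rem}
The factor in \eqref{eq:reduction} is the square root of the volume. A direct coupling argument would give the volume itself, and hence an upper bound on the mixing time that is too large by a factor of two.
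\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\ell$ and $\ell'$ be small. Since $g_{\ell'}\le C$, negligible terms are smaller than $e^{-g_{\ell'}n^2}$. Lemma~\ref{lem:small} therefore gives
\[
 n^{-C}e^{-g_\ell n^2}\le\bar m_\ell(n^2)\le\bar m_{\ell'}(n^2)+e^{-g_{\ell'}n^2}\le n^Ce^{-g_{\ell'}n^2}.
\]
Exchanging $\ell$ and $\ell'$, we obtain $|g_\ell-g_{\ell'}|\lesssim n^{-2}\log n$. The ranges of small side lengths for $n$ and for $2n$ overlap. Summing over $n,2n,4n,\dots$ shows that $g_L$ converges to some $g\in[\gamma,C]$ and that
\begin{equation}\label{eq:gap-rate}
 |g_\ell-g|\lesssim n^{-2}\log n\qquad\text{for all small }\ell .
\end{equation}
Now let $n=\lceil\log L\rceil$ and $\ell=30nR$. By \eqref{eq:gap-rate}, $e^{-g_\ell t}\simeq e^{-gt}$ for $t\le Cn$.

For the upper bound, take $t=g^{-1}\log L+A\log n$ with a large constant $A$. Then $L\,H_\ell(t)\le n^{C-gA}\to0$, and Lemma~\ref{lem:reduction} gives $d_L(t+C\log n)\to0$.

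For the lower bound, take $t=g^{-1}\log L-A\log n$. By Lemma~\ref{lem:small} (i) and (ii), there is $r\in[t-1,t]$ with $Lm_L(r)\ge n^{gA-C}$. For large $A$ this means $Lm_L(r)/R\to\infty$. Consider the set
\[
 \mathcal A\coloneqq\{\phi\,;\,\langle\phi,1\rangle>L^2m_L(r)/2\}.
\]
By \eqref{eq:mean}, Lemma~\ref{lem:small} (i) and Chebyshev's inequality,
\begin{equation}\label{eq:cheb}
 \P(\Phi^+_r\notin\mathcal A)\lesssim\frac{R^2}{(Lm_L(r))^2}\to0 .
\end{equation}
On the other hand, $\mu_L(\mathcal A)\le4\chi/(Lm_L(r))^2\to0$. The law of $\Phi_r^+$ is a mixture of the measures $P^L_{r-1}(\phi,\cdot)$, and $d_L$ is nonincreasing. Hence $d_L(t-2)\ge d_L(r-1)\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
By \eqref{eq:poincare}, $g_\ell\to0$ along a sequence $\ell\to\infty$. For each large $\ell$ in this sequence, choose $n$ for which $\ell$ is small, and let $L$ be the largest even integer not exceeding $e^n$. Fix $A\ge1$. By Lemma~\ref{lem:small} (i) and (ii), there is $r\in[An-1,An]$ with $Lm_L(r)\ge Ln^{-C}e^{-Ag_\ell n}$. Thus $Lm_L(r)/R\to\infty$, and \eqref{eq:cheb} holds. Since $\mu_L$ is symmetric, $\mu_L(\mathcal A)\le1/2$. It follows that $d_L(An-2)\ge1/2-o(1)$. As $A$ is arbitrary, the theorem follows.
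\end{proof}

\section{Estimates on the linearized equation}\label{sec:linear}

The difference $w=v-v'$ of two solutions of \eqref{eq:v} solves
\begin{equation}\label{eq:lin}
 \partial_tw=\Delta w-Uw+f
\end{equation}
with $f=0$ and
\begin{equation}\label{eq:U}
 U=\lambda(v^2+vv'+v'^2)+X_1(v+v')+X_2 .
\end{equation}
For $v=v'$, this is \eqref{eq:intro-J}. By \eqref{eq:K}, the size of $U$ is controlled by the noise alone, so we can restart \eqref{eq:lin} on intervals whose length does not depend on the solutions.

\subsection{Deterministic estimates}

\begin{lem}\label{lem:lin}
Let $A\ge1$ and $\|U_r\|_{-\alpha}\le A$ for $r\in[s,t]$. Let $w$ be a mild solution of \eqref{eq:lin} on $[s,t]$ that is bounded in $\cC^{1/2}$. For $x\in\R^2$, put $N_x=\|w_s\|_{1/2,x}+\sup_{r\in[s,t]}\|f_r\|_{-\alpha,x}$. Then
\begin{equation}\label{eq:lin-short}
 \|w_t\|_{1/2,x}+(t-s)^{1/8}\|w_t\|_{3/4,x}\le CN_x\qquad\text{if }t-s\le cA^{-2},
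\end{equation}
and in general
\begin{equation}\label{eq:lin-long}
 \|w_t\|_{1/2,x}\le Ce^{CA^2(t-s)}N_x .
\end{equation}
If $f=0$ and $w_s\ge0$, then $w_t\ge0$.
\end{lem}

\begin{proof}
Let $\beta\in\{1/2,3/4\}$ and $0<r\le\min\{1,t-s\}$. Since $(\beta+\alpha)/2<1/2$, Duhamel's formula and \eqref{eq:schauder} give
\[
 \|w_{s+r}\|_{\beta,x}\lesssim r^{-(\beta-1/2)/2}\|w_s\|_{1/2,x}+r^{1/2}\sup_{s\le r'\le s+r}\big(A\|w_{r'}\|_{1/2,x}+\|f_{r'}\|_{-\alpha,x}\big).
\]
For $\beta=1/2$ and $r\le cA^{-2}$, the term containing $A$ can be absorbed into the supremum of the left-hand side. Inserting the result into the case $\beta=3/4$ proves \eqref{eq:lin-short}. Restarting at the times $s+jcA^{-2}$ gives \eqref{eq:lin-long}.

For the last claim, let $U^h$ be a spatial mollification of $U$ at scale $h$, and let $w^h$ be the corresponding solution with $w^h_s=w_s$. The potential $U^h$ is bounded, so $w^h\ge0$. By \eqref{eq:lin-long}, $w^h$ is bounded in $\cC^{1/2}$ uniformly in $h$. The difference $w-w^h$ solves \eqref{eq:lin} with source $(U^h-U)w^h$, which tends to zero in $\cC^{-2\alpha}$. Since $2\alpha<1/4$, \eqref{eq:lin-long} also holds with $2\alpha$ in place of $\alpha$. Hence $w^h\to w$.
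\end{proof}

In particular, \eqref{eq:v} preserves the pointwise order of initial conditions in $\cC^{1/2}$. We refer to this as the comparison principle.

\begin{lem}\label{lem:local}
Let $0\le s\le t\le n^2+1$.
\begin{enumerate}
\item On $\Omega_t$, a solution of \eqref{eq:v} with $\|v_s\|_{1/2}\le K^2$ satisfies $\|v_r\|_{1/2}\le K^{10}$ for $r\in[s,t]$.
\item Let $v$ and $v'$ solve \eqref{eq:v} on possibly different tori, with coefficients $X_j$ and $X_j'$. Suppose that $\Omega_t$ occurs for both and that $\|v_s\|_{1/2},\|v_s'\|_{1/2}\le K^2$. Suppose also that, on $B(x,R/2)$, we have $v_s=v_s'$ and $X_j(r)=X_j'(r)$ for all $r\in[s,t]$ and all $j$. Then $v_t(x)-v'_t(x)$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
On a ball of radius $CK^2$ in $\cC^{1/2}$, the nonlinearity of \eqref{eq:v} is a map into $\cC^{-\alpha}$ with size $O(K^6)$ and Lipschitz constant $O(K^4)$. Picard iteration with \eqref{eq:schauder} therefore keeps $v$ in this ball for a time $K^{-9}$. After that time, \eqref{eq:K} applies. This proves (i).

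In (ii), $w=v-v'$ solves \eqref{eq:lin} with $U$ as in \eqref{eq:U} and
\[
 f=(X_1'-X_1)v'^2+(X_2'-X_2)v'+X_3'-X_3 .
\]
By (i), $\|U\|_{-\alpha},\|f\|_{-\alpha}\le K^{22}$. Both $f$ and $w_s$ vanish on $B(x,R/2)$. Hence \eqref{eq:lin-long} gives $|w_t(x)|\lesssim K^{22}\exp(CK^{44}n^2-K^{50}/2)$, which is negligible.
\end{proof}

\subsection{Moving the initial condition into the noise}
Let $1\le t_0\le n^2$. Let $\hat v$ be an adapted solution of \eqref{eq:v} on $\T_L$ started at a time in $[0,t_0-1]$, and put $\hat\Phi=Z+\hat v$. For a bounded predictable function $u$ on $[t_0,t_0+\tau]\times\T_L$, define the Girsanov density
\[
 \Lambda(u)\coloneqq\exp\Big(\frac1{\sqrt2}\int u\,d\xi-\frac14\int u^2\,dx\,dr\Big).
\]
Let $\Pi(u)$ be the conditional law of $\hat\Phi_{t_0+\tau}$ given $\cF_{t_0}$ under $\Lambda(u)\P$. Thus $\Pi(0)=P_\tau^L(\hat\Phi_{t_0},\cdot)$. If $|u-u'|\le b$ for an $\cF_{t_0}$-measurable $b$, then Pinsker's inequality gives
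\begin{equation}\label{eq:pinsker}
 \|\Pi(u)-\Pi(u')\|_{\TV}\le L\tau^{1/2}b .
\end{equation}

\begin{lem}\label{lem:shift}
To each function $\delta$ on $\T_L$ with $\|\delta\|_{1/2}\le K^{3/2}$ one can associate a predictable function $u(\delta)$, determined by $\delta$ and by $\hat v,X_1,X_2$ on $[t_0,t_0+\tau]$, with the following properties.
\begin{enumerate}
\item $u(0)=0$, and $|u_r(\delta)(x)-u_r(\delta')(x)|\lesssim\tau^{-1}\|\delta-\delta'\|_{1/2,x}$ for all $r$ and $x$ and every realization of the noise.
\item If $\delta$ is $\cF_{t_0}$-measurable, then on $\Omega_{t_0}$,
\[
 \|P^L_\tau(\hat\Phi_{t_0}+\delta,\cdot)-\Pi(u(\delta))\|_{\TV}\le\P(\Omega^c\mid\cF_{t_0}).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Put
\begin{equation}\label{eq:A}
 A_1=X_1+3\lambda\hat v,\qquad A_2=X_2+2X_1\hat v+3\lambda\hat v^2 .
\end{equation}
Let $T$ be the first time after $t_0$ at which $\|A_1\|_{-\alpha}+\|A_2\|_{-\alpha}\ge K^{21}$, or $t_0+\tau$ if that comes earlier. Let $\vartheta_r=1-(r-t_0)/\tau$. On $[t_0,T]$ we solve
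\begin{equation}\label{eq:sigma}
 \partial_r\sigma=\Delta\sigma-(A_2+A_1\vartheta\sigma+\lambda\vartheta^2\sigma^2)\sigma,\qquad\sigma_{t_0}=\delta .
\end{equation}
On a ball of radius $CK^{3/2}$ in $\cC^{1/2}$, the nonlinearity has Lipschitz constant at most $K^{23}$, and $\tau^{1/2}K^{23}=K^{-2}$. Picard iteration therefore gives a unique adapted solution in this ball. Define $u(\delta)=\sigma/\tau$ on $[t_0,T]$ and $u(\delta)=0$ afterwards. The difference of two solutions of \eqref{eq:sigma} solves \eqref{eq:lin} with $f=0$ and $\|U\|_{-\alpha}\le K^{23}$. So (i) follows from \eqref{eq:lin-short}.

To prove (ii), write $u=u(\delta)$ and $\rho=\vartheta\sigma$. On $[t_0,T]$,
\[
 \partial_r\rho=\Delta\rho-(A_2+A_1\rho+\lambda\rho^2)\rho-u .
\]
Hence $\hat v+\rho$ solves \eqref{eq:v} with the extra forcing $-u$. Under $\mathbb Q=\Lambda(u)\P$, the shifted noise $\tilde\xi=\xi-u/\sqrt2$ is white, and it equals $\xi$ before $t_0$. We mark the objects built from $\tilde\xi$ with a tilde. With $q=G*u$, we have
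\[
 \tilde Z=Z-q,\qquad\tilde Z'=Z'-G'*u,\qquad\Wick{\tilde Z^j}=\sum_{i=0}^j\binom ji\Wick{Z^i}(-q)^{j-i}.
\]
The last identity holds for mollified fields. It passes to the limit because $q$ is bounded in $\cC^{3/4}$ and $\P$ and $\mathbb Q$ are equivalent.

Since $(\partial_r-\Delta)q=u+G'*u$, it follows that $\tilde v\coloneqq\hat v+\rho+q$ solves \eqref{eq:v} with coefficients $\tilde X_j$ on $[t_0,T]$. Its initial value is $\hat v_{t_0}+\delta$. By uniqueness, $\hat\Phi+\rho=\tilde Z+\tilde v$ coincides on $[t_0,T]$ with the solution of \eqref{eq:sq} driven by $\tilde\xi$ and started from $\hat\Phi_{t_0}+\delta$.

The same identities show that \eqref{eq:A} remains true when $X_j$ and $\hat v$ are replaced by $\tilde X_j$ and $\tilde v-\rho$. On $\Omega_{t_0}$ we have $\|\tilde v_{t_0}\|_{1/2}\le K^2$. On $\tilde\Omega$, Lemma~\ref{lem:local} (i) then gives $\|A_1\|_{-\alpha}+\|A_2\|_{-\alpha}\lesssim K^{20}$ on $[t_0,T]$. By continuity in time, this forces $T=t_0+\tau$, and therefore $\rho_{t_0+\tau}=0$.

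Thus, on $\tilde\Omega$, the solution driven by $\tilde\xi$ equals $\hat\Phi$ at time $t_0+\tau$. Since $\mathbb Q(\tilde\Omega^c\mid\cF_{t_0})=\P(\Omega^c\mid\cF_{t_0})$, this proves (ii).
\end{proof}

\subsection{Proof of Lemma~\ref{lem:small}}

\begin{proof}[Proof of (i)]
Couple the noises on $\T_L$ and $\T_\ell$ so that they agree on $\R\times[-2R,2R]^2$. When $\Omega$ occurs for both, Lemma~\ref{lem:local} (ii) shows that the two versions of $v_t^+$ differ negligibly on $[-1,1]^2$. The complementary event has negligible probability, and the moments are bounded by \eqref{eq:moments}. So the two versions of $v_t^+(0)$ are at negligible distance in $L^2(\P)$, and so are the two versions of $\langle\Phi^+_t,\psi_0\rangle$. This proves the first claim.

Now let $z,z'\in\Z^2$ be at distance more than $10R$ in $\T_L$. Apply this coupling around $z$ and around $z'$, and complete the two noises on $\T_\ell$ independently. The resulting approximations of $\langle\Phi^+_t,\psi_z\rangle$ and $\langle\Phi^+_t,\psi_{z'}\rangle$ are independent, so the covariance of these two variables is negligible. For the other $O(L^2R^2)$ pairs, the covariance is bounded by \eqref{eq:moments}. Summing over $z$ and $z'$ gives the variance bound.
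\end{proof}

\begin{proof}[Proof of (ii)]
Let $\bar d(t)=\sup_{\phi,\phi'}\|P_t^\ell(\phi,\cdot)-P_t^\ell(\phi',\cdot)\|_{\TV}$. If $F$ is bounded and has mean zero under $\mu_\ell$, then $\|P^\ell_{jt}F\|_{L^2(\mu_\ell)}\le2\bar d(t)^j\|F\|_\infty$ for all $j\in\mathbb N$. The spectral measure of $F$ for the self-adjoint operator $P_t^\ell$ is therefore supported in $[0,\bar d(t)]$. Such $F$ are dense among the mean zero functions, so
\begin{equation}\label{eq:dbar}
 e^{-g_\ell t}\le\bar d(t).
\end{equation}

Let $v$ and $\hat v$ correspond to any two initial conditions at time $0$, and put $w=v-\hat v$. We work on $\Omega_t$. By \eqref{eq:K} and the comparison principle, $|w_r|\le v^+_r-v^-_r$ for $r\ge1$. For $2\le r\le t$, \eqref{eq:interp} with $h=\tau$ and \eqref{eq:lin-short} give
\[
 \|w_r\|_{1/2}\le C\tau^{-5/2}\|w_r\|_{L^1}+C\tau^{1/8}\|w_{r-\tau}\|_{1/2}.
\]
We have $C\tau^{1/8}\le1/2$ and $n^3\tau\le1$. Iterating $n^3$ times and using \eqref{eq:mean}, we obtain
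\[
 \E\big[1_{\Omega_t}\|w_t\|_{1/2}\big]\lesssim\tau^{-5/2}\ell^2\bar m_\ell(t)+2^{-n^3}K .
\]
Now apply Lemma~\ref{lem:shift} with $t_0=t$ and $\delta=w_t$, and compare $\Pi(u(\delta))$ with $\Pi(0)$ by \eqref{eq:pinsker}. This shows that $\bar d(t+\tau)$ is at most $n^C\bar m_\ell(t)$ plus a negligible term. Since $g_\ell\le C$ and $t\le n^2$, the claim follows from \eqref{eq:dbar}.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\Phi$ start at time $0$ from $\phi$. Let $\hat\Phi$ start at time $0$ from a sample of $\mu_\ell$ independent of the noise, which we include in $\cF_0$. Apply Lemma~\ref{lem:shift} with $t_0=1$ and $\delta=1_{\Omega_1}(\Phi_1-\hat\Phi_1)$. It shows that $P^\ell_{1+\tau}(\phi,\cdot)$ is within negligible total variation distance of $f\mu_\ell$, where
\[
 f(\hat\Phi_{1+\tau})=\E\big[\Lambda(u(\delta))\mid\hat\Phi_{1+\tau}\big].
\]
By Lemma~\ref{lem:shift} (i), $\frac12\int u(\delta)^2\,dx\,dr\le M$ for a deterministic $M=n^C$. Hence $\E[\Lambda(u(\delta))^p]\le e^{p(p-1)M/2}$ for $p>1$. For $p=1+1/M$, this gives $\|f\|_{L^p(\mu_\ell)}\le2$.

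Put $s=(2\gamma)^{-1}\log M\lesssim\log n$. By Lemma~\ref{lem:lsi}, $\|P_s^\ell f\|_{L^2(\mu_\ell)}\le2$. By reversibility, the evolution of $f\mu_\ell$ after time $s+r$ has density $P^\ell_{s+r}f$, and
\[
 H\big((P^\ell_{s+r}f)\mu_\ell,\mu_\ell\big)\le\|P^\ell_{s+r}f-1\|_{L^2(\mu_\ell)}\le2e^{-g_\ell r}.
\]
By \eqref{eq:hell}, $H_\ell(1+\tau+s+r)$ exceeds $2e^{-g_\ell r}$ by at most a negligible amount. Since $g_\ell\le C$ and $H_\ell\le1$, we conclude that $H_\ell(t)\le n^Ce^{-g_\ell t}$ for all $0\le t\le n^2$.

Finally, let $F(\phi)=\ell^{-2}\langle\phi,1\rangle$. It has mean $m_\ell(t)$ under the law of $\Phi_t^+$ and mean zero under $\mu_\ell$. By \eqref{eq:moments}, its second moment is bounded under both. The Cauchy--Schwarz inequality gives
\[
 \Big|\int F\,d\pi-\int F\,d\pi'\Big|\le\sqrt2\,H(\pi,\pi')\big(\|F\|_{L^2(\pi)}+\|F\|_{L^2(\pi')}\big).
\]
Together with the convexity of $H^2$, this yields $m_\ell(t)\lesssim H_\ell(t-1)$.
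\end{proof}

\section{Analysis of the shifted noise}\label{sec:sparse}

This section contains the proof of Lemma~\ref{lem:reduction}. We view the shifted noise of Lemma~\ref{lem:shift} as a noisy observation of $\delta$.

\subsection{Comparison with an erasure channel}
Let $W$ be a cylindrical Wiener process on an orthogonal sum $\bigoplus_{B\in\mathcal B}\mathfrak H_B$ of finitely many Hilbert spaces. Let $E$ be a finite set, and let $o_B$, $B\in\mathcal B$, be maps defined on $E$. For $\zeta\in E$, let $b(\zeta)=(b^B(\zeta))_{B\in\mathcal B}$ be a predictable process on $[0,\tau]$. We assume that $b^B(\zeta)$ depends on $\zeta$ only through $o_B(\zeta)$, and that $\|b_r^B(\zeta)\|\le\kappa_B$ for constants $\kappa_B$. The process $b^B$ may depend on the past of all components of $W$. Put
\[
 \Lambda_r(\zeta)=\exp\Big(\int_0^r\langle b(\zeta),dW\rangle-\frac12\int_0^r\|b(\zeta)\|^2\,dr'\Big).
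\]
For a probability measure $\pi$ on $E$, let $\mathbb Q_\pi=\sum_\zeta\pi(\zeta)\Lambda_\tau(\zeta)\P$. For $S\subset\mathcal B$, let $\pi_S$ be the law of $o_S(\zeta)\coloneqq(o_B(\zeta))_{B\in S}$ under $\pi$.

\begin{lem}\label{lem:erasure}
Let $\mathbf S$ be a random subset of $\mathcal B$ that contains each $B$ independently with probability at least $1-e^{-\kappa_B^2\tau}$. Then, for all probability measures $\pi,\pi'$ on $E$,
\[
 H^2(\mathbb Q_\pi,\mathbb Q_{\pi'})\le\E\big[H^2(\pi_{\mathbf S},\pi'_{\mathbf S})\big].
\]
\end{lem}

\begin{proof}
The right-hand side increases with $\mathbf S$, so we may assume that the probabilities equal $1-e^{-\kappa_B^2\tau}$. For $S\subset\mathcal B$ and a value $y$ of $o_S$, set
\[
 p_r(y)=\sum_{\zeta:\,o_S(\zeta)=y}\pi(\zeta)\Lambda_r(\zeta),
\]
and define $p'_r(y)$ in the same way from $\pi'$. Let
\[
 F_S(r)=\sum_y\E\sqrt{p_r(y)p'_r(y)} .
\]
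Then $F_S(0)=1-H^2(\pi_S,\pi'_S)$ and $F_\emptyset(\tau)=1-H^2(\mathbb Q_\pi,\mathbb Q_{\pi'})$.

Only those $y$ with $\pi_S(y)\pi'_S(y)>0$ contribute to $F_S$. For such $y$, let $\nu$ be the probability measure on $\{o_S=y\}$ proportional to $\pi\Lambda_r$, and let $\bar b=\int b_r\,d\nu$. Define $\nu'$ and $\bar b'$ in the same way from $\pi'$. Then $dp=p\langle\bar b,dW\rangle$ and $dp'=p'\langle\bar b',dW\rangle$. It\^o's formula gives
\[
 d\sqrt{pp'}=\frac12\sqrt{pp'}\,\langle\bar b+\bar b',dW\rangle-\frac18\sqrt{pp'}\,\|\bar b-\bar b'\|^2\,dr .
\]
The stochastic integral is a martingale because the drifts are bounded. Since $b^B$ depends on $\zeta$ only through $o_B$, \eqref{eq:hell} yields
\[
 \|\bar b^B-\bar b'^B\|^2\le4\kappa_B^2\|\nu_{\{B\}}-\nu'_{\{B\}}\|_{\TV}^2\le8\kappa_B^2H^2(\nu_{\{B\}},\nu'_{\{B\}}).
\]
Directly from the definitions,
\[
 \sum_y\E\Big[\sqrt{p_r(y)p_r'(y)}\,\big(1-H^2(\nu_{\{B\}},\nu'_{\{B\}})\big)\Big]=F_{S\cup\{B\}}(r).
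\]
Therefore, for almost every $r$,
\[
 \frac d{dr}F_S\ge\sum_{B\in\mathcal B}\kappa_B^2\big(F_{S\cup\{B\}}-F_S\big)\eqqcolon(\mathcal LF)_S .
\]
Here $\mathcal L$ generates the Markov chain on subsets of $\mathcal B$ that adds $B$ at rate $\kappa_B^2$. Since $e^{t\mathcal L}$ preserves positivity, $r\mapsto e^{(\tau-r)\mathcal L}F(r)$ is nondecreasing. Hence $F_\emptyset(\tau)\ge(e^{\tau\mathcal L}F(0))_\emptyset=\E[F_{\mathbf S}(0)]$, which is the claim.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:reduction}}

\begin{proof}
Put $t_1=t+1$ and $t_2=t_1+s$, where $s=C\log n\ge2$ is fixed in Step~2. Let $\Phi=Z+v$ and $\Phi'=Z+v'$ be the solutions on $\T_L$ started at time $0$ from $\phi$ and $\phi'$, with the same noise. Objects derived from $\Phi'$ carry a prime. We bound the distance between the laws of $\Phi_{t_2+\tau}$ and $\Phi'_{t_2+\tau}$ uniformly in $\phi$ and $\phi'$. Integrating $\phi'$ against $\mu_L$ then gives \eqref{eq:reduction}.

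\smallskip
\emph{Step 1: Blocks and local copies.}
Tile $\T_L$ by squares of side $L/\lfloor L/R\rfloor\in[R,2R]$, which we call blocks. Let $\mathcal B$ be the set of blocks, with the $\ell^\infty$ distance of the block lattice. For a block or a set of blocks $\Gamma$, let $\Gamma^{[j]}\subset\T_L$ be the union of the blocks within distance $j$ of $\Gamma$. Call two blocks linked if their distance is at most $7$. Let $\mathfrak G$ be the family of sets of at most $n$ blocks that are connected by links. Then $|\mathfrak G|\le L^2C^n$.

For $\Gamma\in\mathfrak G$, the set $\Gamma^{[3]}$ lies in a square of side $14nR$, which we identify with a square in $\T_\ell$. Let $\xi^\Gamma$ be the white noise on $\R\times\T_\ell$ that equals $\xi$ on $\R\times\Gamma^{[3]}$ and is completed by a new noise, independent of everything else. Let $\theta_\Gamma$ be a cutoff with $\|\theta_\Gamma\|_{C^1}\lesssim1$ that equals one on $\Gamma^{[2]}$ and is supported in $\Gamma^{[3]}$. Let $v^\Gamma$ solve \eqref{eq:v} for the noise $\xi^\Gamma$, starting at time $1$ from $\theta_\Gamma v_1$. We write $\Phi^\Gamma$ for the corresponding solution of \eqref{eq:sq}.

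Let $\Upsilon$ be uniform on $[0,1]$ and independent of all the noises. We add $\Upsilon$ and the new noises to the filtration. Let $\Omega^*\in\cF_{t_2}$ be the event that $\Omega_{t_2}$ occurs for $\xi$ and for every $\xi^\Gamma$. Its complement has negligible probability. By Lemma~\ref{lem:local} (ii),
\begin{equation}\label{eq:copy}
 \max_{\Gamma\in\mathfrak G}\sup_{\Gamma^{[1]}}|v^\Gamma_{t_2}-v_{t_2}|\quad\text{is negligible on }\Omega^* .
\end{equation}
Finally, let $\cH$ be generated by $\Upsilon$ and by all the noises in the time intervals $(-\infty,1]$ and $[t_1,t_2]$.

\smallskip
\emph{Step 2: A sparse set of blocks.}
Let $\hat v$ and $\check v$ solve \eqref{eq:v} on $\T_L$, starting at time $t_1+1$ from $-K$ and $K$, respectively. Define $\hat v^B$ and $\check v^B$ in the same way from $\xi^{\{B\}}$. These functions depend only on the noises after time $t_1$. Call $B$ \emph{bad} if
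\[
 \int_{\T_\ell}(\check v^B_{t_2}-\hat v^B_{t_2})\,dx>R^{-30},
\]
and \emph{good} otherwise. By \eqref{eq:mean}, Lemma~\ref{lem:small} (iii) and $g_\ell\ge\gamma$,
\[
 \P(B\text{ is bad})\le2R^{30}\ell^2m_\ell(s)\le n^Ce^{-\gamma s}.
\]
We fix $s=C\log n$ so that this is at most $R^{-1/2}$.

Let $\mathbf S$ consist of all bad blocks, together with each other block with probability $R^{-1/2}$, independently of everything else. The events $\{B\in\mathbf S\}$ have probability at most $2R^{-1/2}$, and they are independent for blocks at mutual distance at least $7$. Among any $n$ blocks, at least $n/169$ are at mutual distance at least $7$. Call the components of $\mathbf S$ under links its clusters. Then
\begin{equation}\label{eq:perc}
 \P(\text{some cluster of $\mathbf S$ has at least $n$ blocks})\le L^2C^n(2R^{-1/2})^{n/169}=o(1).
\end{equation}

\smallskip
\emph{Step 3: Rounding.}
Put $\delta=v_{t_2}-\hat v_{t_2}$. On $\Omega^*$, \eqref{eq:K} and the comparison principle give
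\[
 \|\delta\|_{3/4}\le2K,\qquad0\le\delta\le\check v_{t_2}-\hat v_{t_2}.
\]
By Lemma~\ref{lem:local} (ii), $\check v_{t_2}$ and $\hat v_{t_2}$ differ negligibly on $B^{[1]}$ from $\check v^B_{t_2}$ and $\hat v^B_{t_2}$. Hence $\|\delta\|_{L^1(B^{[1]})}\le2R^{-30}$ for every good $B$.

Let $\varepsilon=\lceil e^{12n}\rceil^{-1}$. For $y$ in the grid $\varepsilon\Z^2/L\Z^2$, let $\zeta_y$ be the integer $\lfloor\delta(y)/\varepsilon+\Upsilon\rfloor$, truncated to $[-\varepsilon^{-2},\varepsilon^{-2}]$. Thus $\zeta=(\zeta_y)$ takes values in a finite set $E$. Define
\[
 I\zeta=\varepsilon\sum_y\zeta_y\,\psi_0\big((\cdot-y)/\varepsilon\big).
\]
On $\Omega^*$ there is no truncation, and $|\varepsilon\zeta_y-\delta(x)|\lesssim K\varepsilon^{3/4}$ for $|x-y|\le2\varepsilon$. It follows that $\|I\zeta-\delta\|_\infty\lesssim K\varepsilon^{3/4}$ and $\|\nabla I\zeta\|_\infty\lesssim K\varepsilon^{-1/4}$. Treating distances below and above $\varepsilon$ separately, we obtain
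\begin{equation}\label{eq:round}
 \|I\zeta-\delta\|_{1/2}\lesssim K\varepsilon^{1/4}.
\end{equation}

Let $\omega_B$ be a cutoff with $\|\omega_B\|_{C^1}\lesssim1$ that equals one within distance $R/2$ of $B$ and vanishes beyond distance $R-2$. Then $\omega_BI\zeta$ depends only on $o_B(\zeta)\coloneqq(\zeta_y)_{y\in B^{[1]}}$. Set $\beta_B=R^{-2}$ if $B$ is good and $\beta_B=K^{3/2}$ if $B$ is bad. By \eqref{eq:round}, and by \eqref{eq:interp} with $h=R^{-10}$ applied to $\omega_B\delta$,
\begin{equation}\label{eq:noclip}
 \|\omega_BI\zeta\|_{1/2}\le\beta_B\qquad\text{for all }B,\text{ on }\Omega^* .
\end{equation}

\smallskip
\emph{Step 4: Localizing the shift.}
Apply Lemma~\ref{lem:shift} with $t_0=t_2$ and the solution $\hat v$ from Step~2. For every element $\zeta$ of $E$, define
\[
 \bar u(\zeta)=\sum_{B\in\mathcal B}1_B\,u(\omega_BI\zeta)\,1_{\{\|\omega_BI\zeta\|_{1/2}\le\beta_B\}} .
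\]
This is a function of $\zeta$, of $\cH$-measurable data and of the noise after $t_2$.

Now let $\zeta$ be the random vector of Step~3. On $\Omega^*$, all the indicators involving $\beta_B$ equal one by \eqref{eq:noclip}. For $x\in B$, \eqref{eq:round} gives
\[
 \|\delta-\omega_BI\zeta\|_{1/2,x}\lesssim K\varepsilon^{1/4}+Ke^{-R/2}.
\]
By Lemma~\ref{lem:shift} (i), $|\bar u(\zeta)-u(\delta)|\le n^Ce^{-3n}$. Since $L\le e^n$, \eqref{eq:pinsker} and Lemma~\ref{lem:shift} (ii) show that the law of $\Phi_{t_2+\tau}$ is within total variation distance $o(1)$ of $\E[\Pi(\bar u(\zeta))]$. The same holds for $\Phi'$ and $\zeta'$, with the same map $\bar u$.

Let $\pi$ and $\pi'$ be the conditional laws of $\zeta$ and $\zeta'$ given $\cH$. Conditionally on $\cH$, we are in the setting of Lemma~\ref{lem:erasure}, with $\mathfrak H_B=L^2(B)$ and $b=\bar u/\sqrt2$. By Lemma~\ref{lem:shift} (i), we can take $\kappa_B=CR\tau^{-1}\beta_B$. For good blocks, $\kappa_B^2\tau\lesssim R^{-1}$, so the set $\mathbf S$ of Step~2 satisfies the assumption of that lemma. The field $\hat\Phi_{t_2+\tau}$ is a function of $\cH$-measurable data and of the noise after $t_2$. Using \eqref{eq:hell} and Jensen's inequality, we conclude that
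\begin{equation}\label{eq:step4}
 \|P^L_{t_2+\tau}(\phi,\cdot)-P^L_{t_2+\tau}(\phi',\cdot)\|_{\TV}\le\Big(2\,\E\big[H^2(\pi_{\mathbf S},\pi'_{\mathbf S})\big]\Big)^{1/2}+o(1).
\end{equation}

\smallskip
\emph{Step 5: Factorization over the clusters.}
For $\Gamma\in\mathfrak G$ and grid points $y\in\Gamma^{[1]}$, define $\zeta^\Gamma_y$ in the same way as $\zeta_y$, with $v^\Gamma_{t_2}$ in place of $v_{t_2}$. Let $\mathcal M$ be the event that $\zeta^\Gamma_y\ne\zeta_y$ or $\zeta'^\Gamma_y\ne\zeta'_y$ for some such $\Gamma$ and $y$. For real $x$ and $x'$, we have $\P(\lfloor x+\Upsilon\rfloor\ne\lfloor x'+\Upsilon\rfloor)\le|x-x'|$. There are at most $e^{Cn}$ pairs $(\Gamma,y)$. Hence $\P(\mathcal M)$ is negligible by \eqref{eq:copy}.

Let $\pi^\Gamma$ and $\pi'^\Gamma$ be the conditional laws of $\zeta^\Gamma$ and $\zeta'^\Gamma$ given $\cH$. The vector $\zeta^\Gamma$ is a function of $\Phi^\Gamma_{t_1}$ and of $\cH$-measurable data, and $\zeta'^\Gamma$ is the same function of $\Phi'^\Gamma_{t_1}$. Given $\cH$, these two fields have the laws $P^\ell_t(\Phi^\Gamma_1,\cdot)$ and $P^\ell_t(\Phi'^\Gamma_1,\cdot)$. Consequently,
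\[
 H(\pi^\Gamma,\pi'^\Gamma)\le2H_\ell(t).
\]

Let $S\subset\mathcal B$ be a set whose clusters $\Gamma_1,\dots,\Gamma_J$ all belong to $\mathfrak G$. The sets $\Gamma_i^{[3]}$ are disjoint. So the restrictions of the noises $\xi^{\Gamma_i}$ to $[1,t_1]$ are independent of each other and of $\cH$, and the vectors $\zeta^{\Gamma_i}$ are conditionally independent given $\cH$. Therefore $\pi_S$ is within total variation distance $\P(\mathcal M\mid\cH)$ of $\bigotimes_i\pi^{\Gamma_i}$, and likewise for $\pi'_S$. By the triangle inequality, \eqref{eq:hell} and $J\le L^2$,
\[
 H^2(\pi_S,\pi'_S)\lesssim L^2H_\ell(t)^2+\P(\mathcal M\mid\cH).
\]
Together with \eqref{eq:perc}, this gives $\E[H^2(\pi_{\mathbf S},\pi'_{\mathbf S})]\lesssim L^2H_\ell(t)^2+o(1)$. Inserting this bound into \eqref{eq:step4} completes the proof.
\end{proof}

\appendix

\section{A priori estimates}

The $X_j$ are Wiener polynomials of degree at most three, and their law near a point does not depend on $L$. The standard estimates on Wick powers \cite{DPD03,MW17} and Gaussian hypercontractivity give, for every $\alpha>0$,
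\begin{equation}\label{eq:tail}
 \P\Big(\max_j\sup_{s\le r\le s+1}\|\psi_zX_j(r)\|_{-\alpha}>x\Big)\le Ce^{-cx^{2/3}},
\end{equation}
uniformly in $L$, $s$ and $z$.

We quote the following deterministic coming down from infinity estimate. It is the first bound of \cite[Lemma~A.1]{Nag26}, with $\eta=3/4$ and $\varepsilon=1/4$, after a translation and a linear change of time. Local bounds of this kind go back to \cite{MoW20}; see also \cite[Section~2.5]{BDW25}.

\begin{lem}\label{lem:cdfi}
There are $\alpha\in(0,1/8)$ and $\kappa,k>0$ such that every solution of \eqref{eq:v} on $[s,t]$, with $0<t-s\le1$, satisfies
\[
 \|\psi_zv_t\|_{3/4}\le\frac C{t-s}\Big(1+\max_j\sup_{s\le r\le t}\sup_{z'\in\Z^2}(1+|z-z'|)^{-\kappa}\|\psi_{z'}X_j(r)\|_{-\alpha}\Big)^k
\]
for all $z\in\Z^2$. The constant depends neither on $L$ nor on $v_s$.
\end{lem}

Combining this with \eqref{eq:tail}, we obtain, for every $p\ge1$ and every solution started at a time $s\le t-1$,
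\begin{equation}\label{eq:moments}
 \E\Big[\|\psi_zv_t\|_{3/4}^p+\|\psi_z\Phi_t\|_{-\alpha}^p+\|\psi_z\Wick{\Phi_t^3}\|_{-\alpha}^p\Big]\le C_p,
\end{equation}
uniformly in $L$, $z$ and the initial condition. By invariance, the bounds on $\Phi_t$ also hold under $\mu_L$.

\begin{lem}\label{lem:gap-upper}
For every $\lambda>0$ and $a\in\R$, we have $\sup_Lg_L<\infty$.
\end{lem}

\begin{proof}
Let $\Phi$ be stationary, and put $F(\phi)=\langle\phi,\psi_0\rangle$. By \eqref{eq:sq}, the increment $F(\Phi_{1+r})-F(\Phi_1)$ is the sum of a centered Gaussian variable of variance $2r\|\psi_0\|_{L^2}^2$ and the time integral of a drift. By \eqref{eq:moments}, this integral has norm at most $Cr$ in $L^2(\P)$. Hence
\[
 2(\Var_{\mu_L}F)^{1/2}\ge\|F(\Phi_{1+r})-F(\Phi_1)\|_{L^2(\P)}\ge\sqrt{2r}\,\|\psi_0\|_{L^2}-Cr .
\]
A small fixed $r$ gives $\Var_{\mu_L}F\ge c$ for all $L$, and \eqref{eq:poincare} concludes the proof.
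\end{proof}

\begin{thebibliography}{DHYZ25}

\bibitem[ATW06]{ATW06}
M.~Arnaudon, A.~Thalmaier and F.-Y.~Wang, Harnack inequality and heat kernel estimates on manifolds with curvature unbounded below, \emph{Bull. Sci. Math.} 130 (2006), 223--233.

\bibitem[BCD11]{BCD11}
H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \emph{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem[BD24]{BD24}
R.~Bauerschmidt and B.~Dagallier, Log-Sobolev inequality for the $\varphi^4_2$ and $\varphi^4_3$ measures, \emph{Comm. Pure Appl. Math.} 77 (2024), 2579--2612.

\bibitem[BDW25]{BDW25}
R.~Bauerschmidt, B.~Dagallier and H.~Weber, Holley--Stroock uniqueness method for the $\varphi^4_2$ dynamics, arXiv:2504.08606.

\bibitem[BHP23]{BHP23}
G.~Barrera, M.~A.~H\"ogele and J.~C.~Pardo, The cutoff phenomenon for the stochastic heat and wave equation subject to small L\'evy noise, \emph{Stoch. Partial Differ. Equ. Anal. Comput.} 11 (2023).

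\bibitem[DD20]{DD20}
G.~Da Prato and A.~Debussche, Gradient estimates and maximal dissipativity for the Kolmogorov operator in $\Phi^4_2$, \emph{Electron. Commun. Probab.} 25 (2020), Paper No.~9.

\bibitem[DHYZ25]{DHYZ25}
P.~Duch, M.~Hairer, J.~Yi and W.~Zhao, Ergodicity of infinite volume $\Phi^4_3$ at high temperature, arXiv:2508.07776.

\bibitem[Dia96]{Dia96}
P.~Diaconis, The cutoff phenomenon in finite Markov chains, \emph{Proc. Nat. Acad. Sci. U.S.A.} 93 (1996), 1659--1664.

\bibitem[DPD03]{DPD03}
G.~Da Prato and A.~Debussche, Strong solutions to the stochastic quantization equations, \emph{Ann. Probab.} 31 (2003), 1900--1916.

\bibitem[Gro75]{Gro75}
L.~Gross, Logarithmic Sobolev inequalities, \emph{Amer. J. Math.} 97 (1975), 1061--1083.

\bibitem[Hai14]{Hai14}
M.~Hairer, A theory of regularity structures, \emph{Invent. Math.} 198 (2014), 269--504.

\bibitem[HM18]{HM18}
M.~Hairer and J.~Mattingly, The strong Feller property for singular stochastic PDEs, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018), 1314--1340.

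\bibitem[KT25]{KT25}
F.~Kunick and P.~Tsatsoulis, Gradient-type estimates for the dynamic $\varphi^4_2$-model, \emph{Stochastic Process. Appl.} 181 (2025), Paper No.~104548.

\bibitem[LS13]{LS13}
E.~Lubetzky and A.~Sly, Cutoff for the Ising model on the lattice, \emph{Invent. Math.} 191 (2013), 719--755.

\bibitem[LS16]{LS16}
E.~Lubetzky and A.~Sly, Information percolation and cutoff for the stochastic Ising model, \emph{J. Amer. Math. Soc.} 29 (2016), 729--774.

\bibitem[MoW20]{MoW20}
A.~Moinat and H.~Weber, Space-time localisation for the dynamic $\Phi^4_3$ model, \emph{Comm. Pure Appl. Math.} 73 (2020), 2519--2555.

\bibitem[MW17]{MW17}
J.-C.~Mourrat and H.~Weber, Global well-posedness of the dynamic $\Phi^4$ model in the plane, \emph{Ann. Probab.} 45 (2017), 2398--2476.

\bibitem[Nag26]{Nag26}
H.~Nagoji, Maximal dissipativity for the Dirichlet operator associated to the dynamical $\Phi^4$ model on the plane, arXiv:2611.19677.

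\bibitem[PW17]{PW17}
Y.~Polyanskiy and Y.~Wu, Strong data-processing inequalities for channels and Bayesian networks, in \emph{Convexity and concentration}, Springer, 2017, 211--249.

\bibitem[PW19]{PW19}
Y.~Polyanskiy and Y.~Wu, Application of the information-percolation method to reconstruction problems on graphs, \emph{Math. Stat. Learn.} 2 (2019), 1--24.

\bibitem[RZZ17]{RZZ17}
M.~R\"ockner, R.~Zhu and X.~Zhu, Restricted Markov uniqueness for the stochastic quantization of $P(\Phi)_2$ and its applications, \emph{J. Funct. Anal.} 272 (2017), 4263--4303.

\bibitem[Sal25]{Sal25}
J.~Salez, Cutoff for non-negatively curved diffusion processes, arXiv:2501.01304.

\bibitem[TW18]{TW18}
P.~Tsatsoulis and H.~Weber, Spectral gap for the stochastic quantization equation on the 2-dimensional torus, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 54 (2018), 1204--1249.

\bibitem[YS26]{YS26}
S.~Yang and A.~Sly, Information percolation and cutoff for Potts Glauber dynamics, arXiv:2608.26259.

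\end{thebibliography}

\end{document}
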